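\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Weak containment on Stonean spaces]{Weak containment and amenability for inverse semigroups acting on Stonean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an inverse semigroup of partial homeomorphisms of a Stonean space has weak containment if and only if it is amenable. No exactness is assumed. It follows that the maximal and reduced (uniform) Roe algebras of a bounded geometry metric space agree if and only if the space has property~A, and that a discrete group is exact if and only if its action on its Stone--\v{C}ech compactification has weak containment. For a subsemigroup $S$ of a group, exactness of $C^\ast_r(S)$ is equivalent to weak containment for the left inverse hull with coefficients in $\ell^\infty(S)$.
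\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{norling}, Norling factored the regular representation of Li's full $C^\ast$-algebra \cite{li} of a left cancellative semigroup $S$ through the $C^\ast$-algebras of an inverse semigroup, the left inverse hull $I_l(S)$. The analytic part of this factorization is the map
\[
C^\ast_0(I_l(S))\xrightarrow{\ \Lambda_0\ }C^\ast_{r,0}(I_l(S)),
\]
whose injectivity is called \emph{weak containment}. Building on Milan's work \cite{milan}, he showed that for cancellative left reversible $S$ weak containment is the same as left amenability. This extends Hulanicki's theorem for groups. It leads to the question of how far weak containment is a form of amenability for inverse semigroups and their groupoids.

Amenability of an \'etale groupoid implies weak containment. The converse is false by an example of Willett \cite{willett}, and Alekseev and Finn-Sell \cite{afs} found a principal counterexample. The converse does hold under an exactness hypothesis. This is due to Matsumura \cite{matsumura} and Buss, Echterhoff and Willett \cite{bew2} for group actions, to Buss, Ferraro and Sehnem \cite{bfs} for partial actions and semigroups, and to Kranz \cite{kranz} for groupoids.

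These theorems give no information when the amenability in question is itself exactness. A discrete group $G$ is exact if and only if it acts amenably on $\beta G$. Buss, Echterhoff and Willett \cite{bew1} asked whether injectivity of
\[
\ell^\infty(G)\rtimes_{\max}G\longrightarrow\ell^\infty(G)\rtimes_rG
\]
already forces $G$ to be exact, and they showed that injectivity fails for certain non-exact groups. The problem is also posed by Anantharaman-Delaroche \cite{ad}, who settles the analogous question for $\beta G\setminus G$ using the theorem of Roe and Willett on ghost operators \cite{rw}. There is a geometric version. If a metric space of bounded geometry has Yu's property~A \cite{yu}, then its maximal and reduced Roe algebras agree \cite{sw}. To our knowledge the converse has been open.

We answer both questions by proving a Hulanicki theorem for a class of inverse semigroups. Let $Z$ be a Stonean space, that is, an extremally disconnected compact Hausdorff space. Let $T$ be any inverse semigroup of homeomorphisms between clopen subsets of $Z$. Together with $C(Z)$ it generates a full and a reduced $C^\ast$-algebra, and there is a canonical map
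\[
C^\ast(Z,T)\xrightarrow{\ \Lambda\ }C^\ast_r(Z,T).
\]
Our main result, Theorem~\ref{thm:main}, is that \emph{$\Lambda$ is injective if and only if $T$ is amenable, if and only if $C^\ast_r(Z,T)$ is nuclear.} In other words, weak containment and amenability agree for all principal \'etale groupoids with Stonean unit space. Neither of the two hypotheses on the groupoid can be omitted.

The theorem applies to uniform Roe algebras, to $\beta G$, to the universal minimal flow of $G$, and to the Furstenberg boundary of a $C^\ast$-simple group. It shows that the maximal injective crossed product of \cite{bew1} is the reduced one precisely for exact groups. It also applies to every left cancellative semigroup $S$, once the diagonal of $C^\ast_r(S)$ is enlarged to $\ell^\infty(S)$.

The new step is to deduce property~A from weak containment. If property~A fails, then the orbits contain finite graphs in which small sets expand, by work of Sako \cite{sako} and Elek \cite{elek}. Random sampling turns these into graphs of large girth and large average degree. The sampling is a finite form of the Gaboriau--Lyons theorem \cite{gl}, in the spirit of Kun \cite{kun} and Thom \cite{thom}. A theorem of Marcus, Spielman and Srivastava \cite{mss} provides signs on the edges which make the top eigenvalue small. Because the girth is large, the signs can be removed on any bounded number of points, and this produces a state on the full algebra which does not notice them. Once property~A is known, amenability follows by Matsumura's method.

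The first part of the paper contains the topological and combinatorial preparations. In the second part we introduce the $C^\ast$-algebras, prove the main theorem, and turn to metric spaces, groups and left cancellative semigroups.

\section{Semigroups and graphs}

\subsection{Inverse semigroups on Stonean spaces}

A compact Hausdorff space is \emph{Stonean} if the closure of every open set is open. The basic example is $\beta X$ for a discrete set $X$. In a Stonean space the clopen sets form a basis, disjoint open sets have disjoint closures, and a bounded continuous function on an open set extends continuously to the closure of that set; see \cite{gj}.

Throughout, $Z$ is Stonean and $T$ is an inverse semigroup of homeomorphisms between clopen subsets of $Z$, containing the identity map. We assume that $T$ is closed under restriction to clopen sets. Adjoining these restrictions changes none of the notions below. No countability is assumed. For $s,t\in T$ put
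\[
\gr(t)=\{(tz,z):z\in\dom t\},\qquad [s=t]=\{z\in\dom s\cap\dom t:sz=tz\}.
\]
The first lemma is a version of Frol\'ik's theorem \cite{frolik}.

\begin{lemma}\label{lem:frolik}
The set $[s=t]$ is clopen for all $s,t\in T$.
\end{lemma}
\begin{proof}
It is the fixed point set of $r=s^{-1}t$. By Zorn's lemma there is a maximal open set $V\subset\dom r$ with $rV\cap V=\varnothing$. Its closure is open and has the same property, so $V$ is clopen. The clopen set $V'=\dom r\cap(V\cup rV\cup r^{-1}V)$ contains no fixed point. If some $z\in\dom r\setminus V'$ were not fixed, it would have a neighbourhood $W\subset\dom r\setminus V'$ with $rW\cap W=\varnothing$, and $V\cup W$ would contradict maximality. So the fixed point set is $\dom r\setminus V'$.
\end{proof}

It follows that a finite union of sets $\gr(t)$ can be rewritten as a finite disjoint union of such sets. It also follows that the orbit equivalence relation $\mathcal G_T=\bigcup_t\gr(t)$, with the sets $\gr(t)$ as a basis, is a principal Hausdorff \'etale groupoid. Every principal \'etale groupoid with Stonean unit space arises in this way from its compact open bisections.

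\begin{definition}
A subset of $Z\times Z$ is \emph{controlled} if it is covered by finitely many sets $\gr(t)$. A kernel $m:Z\times Z\to\C$ is \emph{controlled} if it vanishes off a controlled set. It is \emph{continuous} if $z\mapsto m(tz,z)$ is continuous on $\dom t$ for each $t\in T$.
\end{definition}

For a continuous kernel, $z\mapsto m(sz,tz)$ is continuous on $\dom s\cap\dom t$.

\begin{definition}\label{def:A}
$T$ has \emph{property A} if for every controlled set $E$ and every $\epsilon>0$ there is a controlled kernel $m\geq0$ such that
\[
\sum_w m(w,z)=1\quad(z\in Z),\qquad \sum_w|m(w,y)-m(w,z)|\leq\epsilon\quad((y,z)\in E).
\]
$T$ is \emph{amenable} if $m$ can always be chosen continuous.
\end{definition}

Amenability of $T$ is the usual amenability of $\mathcal G_T$ \cite[Section 5.6]{bo}. Property~A does not refer to the topology, so it makes sense for an inverse semigroup of partial bijections of any set.

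We will need these conditions in coordinates. Let $t_1,\dots,t_N\in T$ have disjoint graphs. A kernel supported on these graphs has the form $m_f$, where $f=(f_1,\dots,f_N)$, the function $f_j$ vanishes off $\dom t_j$, and $m_f(t_jz,z)=f_j(z)$. Given $t\in T$, choose $r_1,\dots,r_q\in T$ whose graphs partition the union of the graphs of the maps $t_jt$ and $t_j|_{\dom t}$. For $z\in\dom t$ we then have
\begin{equation}\label{eq:coord}
\sum_w|m_f(w,tz)-m_f(w,z)|=\sum_{l=1}^q|(L_{t,l}f)(z)|,
\end{equation}
where
\[
L_{t,l}f=\sum_{j=1}^N\bigl(1_{[r_l=t_jt]}\,(f_j\circ t)-1_{[r_l=t_j]}\,f_j\bigr).
\]
Here $f_j\circ t$ is extended by zero, so $L_{t,l}f$ vanishes off $\dom t$.

\begin{lemma}\label{lem:beta}
Let $T_0$ be an inverse semigroup of partial bijections of a set $X$, containing the identity and closed under restriction. Let $T$ consist of the continuous extensions of its elements to clopen subsets of $\beta X$. Then $T$ is amenable if and only if $T_0$ has property~A on $X$.
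\end{lemma}
\begin{proof}
The set $X$ is $T$-invariant, so kernels on $\beta X$ can be restricted to $X$. Conversely, let $m_f$ be a kernel on $X$ as in Definition~\ref{def:A}. The bounded functions $f_j$ extend continuously to $\beta X$. The extended maps $t_j$ still have disjoint graphs, since for $i\neq j$ the open set $[t_i=t_j]$ misses $X$. By \eqref{eq:coord}, the required relations are relations between continuous functions, so they pass from $X$ to $\beta X$.
\end{proof}

\subsection{Property A and expansion of small sets}

Graphs are undirected, without loops or multiple edges. In this subsection and the next, $\Gamma$ is a graph with all degrees at most $D$. We say that $\Gamma$ has \emph{property A} if for every $\epsilon>0$ there are $k$ and probability measures $m_x$, supported within distance $k$ of $x$, such that $\norm{m_x-m_y}_1\leq\epsilon$ for adjacent $x,y$.

A graph on $Z$ is \emph{controlled} if its adjacency relation is. Such a graph has bounded degree, and the pairs at distance at most $k$ form a controlled set. Hence if $T$ fails property~A, then so does some controlled graph.

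\begin{definition}
A finite nonempty set $F$ of vertices is \emph{$(h,k)$-expanding} if every $B\subset F$ with $|B|\leq k$ is joined to $F\setminus B$ by at least $h|B|$ edges.
\end{definition}

The next lemma is Elek's theorem \cite{elek}, which rests on \cite{sako} and answers a question from \cite{ula}. We include a proof.

\begin{lemma}\label{lem:expand}
If $\Gamma$ fails property~A, then there is $h>0$ such that $\Gamma$ contains an $(h,k)$-expanding set for every $k$.
\end{lemma}
\begin{proof}
Suppose not, and let $0<\epsilon<1$. Choose $\delta\in(0,1)$, then $M>1$, then $h>0$, so that each of $2D\delta$, $\log(1/\delta)/\log M$ and $2hM$ is at most $\epsilon/3$. Choose $k$ so that there is no $(h,k)$-expanding set. By repeatedly removing a subset with small boundary, we can partition any finite set $F$ into parts of size at most $k$ while cutting at most $h|F|$ of its edges.

Let $p$ be a probability vector on the edges of a finite set $F$. We claim that some partition of $F$ into parts of size at most $k$ cuts edges of total weight at most $\epsilon$. Put $\mu(x)=\sum_{e\ni x}p(e)$, so that $\sum_x\mu(x)=2$. Vertices with $\mu(x)=0$ can be made singletons at no cost. An edge $\{x,y\}$ with $\mu(x)<\delta\mu(y)$ has weight at most $\delta\mu(y)$. So these edges have total weight at most $2D\delta$. For $\tau\in[0,1)$ consider the layers
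\[
F_j=\{x\in F:M^{j+\tau}\leq\mu(x)<M^{j+1+\tau}\},\qquad j\in\mathbb Z.
\]
If $\tau$ is uniformly random, each remaining edge joins different layers with probability at most $\log(1/\delta)/\log M$. Fix $\tau$ for which the remaining edges between layers have total weight at most $\epsilon/3$. Now partition each layer as in the first paragraph. This cuts at most $h|F_j|$ edges in $F_j$, each of weight at most $M^{j+1+\tau}$. The total is at most $hM\sum_x\mu(x)=2hM$. This proves the claim.

By the minimax theorem there is a random partition of $F$ into parts of size at most $k$ which cuts each edge with probability at most $\epsilon$. We may take the parts to be connected. Let $m^F_x$ be the expectation of the uniform measure on the part containing $x$. It is supported within distance $k$ of $x$, and $\norm{m_x^F-m_y^F}_1\leq2\epsilon$ for adjacent $x,y\in F$. Take a pointwise limit along an ultrafilter as $F$ increases. This shows that $\Gamma$ has property~A, a contradiction.
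\end{proof}

Let $\Delta_F$ be the Laplacian of the graph induced on $F$, so that $\ip{\Delta_Ff,f}$ is the sum of $|f(x)-f(y)|^2$ over the edges in $F$. The matrix $Q=1-\Delta_F/2D$ is symmetric, stochastic and positive semidefinite.

\begin{lemma}\label{lem:cheeger}
Let $F$ be $(h,k)$-expanding, and put $\rho=1-h^2/4D^2$.
\begin{enumerate}
\item If $f\in\ell^2(F)$ is supported on at most $k$ points, then $\ip{\Delta_Ff,f}\geq\frac{h^2}{2D}\norm f^2$.
\item If $(D+1)^j\leq k$, then $Q^j(x,x)\leq\rho^j$ for all $x\in F$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This is Cheeger's argument. We may assume $f\geq0$. Apply the expansion inequality to the sets $\{f^2>\lambda\}$ and integrate over $\lambda>0$. By Cauchy--Schwarz,
\[
h\norm f^2\leq\sum_{\text{edges}}|f(x)^2-f(y)^2|\leq\ip{\Delta_Ff,f}^{1/2}\,(2D)^{1/2}\norm f.
\]

(2) The ball $B$ of radius $j$ about $x$ in $F$ has at most $k$ points, so $0\leq1_BQ1_B\leq\rho$ by (1). Moreover $Q^j(x,x)=(1_BQ1_B)^j(x,x)$.
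\end{proof}

Call a set of vertices \emph{$j$-sparse} if its distinct points are at distance more than $2j$ in $\Gamma$.

\begin{lemma}\label{lem:sparse}
Let $\Gamma$ be a controlled graph on $Z$, and let $j\geq1$.
\begin{enumerate}
\item Every $z\in Z$ has a clopen $j$-sparse neighbourhood.
\item If $V$ is $j$-sparse and $F$ is $(h,k)$-expanding with $k\geq j$, then $|V\cap F|\leq|F|/j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The pairs at distance at most $2j$ are covered by the graphs of finitely many $t\in T$. For each such $t$, Lemma~\ref{lem:frolik} gives a clopen neighbourhood $W$ of $z$ which misses $\dom t$, or is fixed pointwise by $t$, or satisfies $tW\cap W=\varnothing$. Intersect these neighbourhoods.

(2) Every connected component of $F$ has more than $k$ points. So the balls of radius $j$ in $F$ about the points of $V\cap F$ have more than $j$ points each. They are disjoint.
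\end{proof}

\subsection{Signed graphs of large girth}

For a finite graph $Y$ we write $|Y|$ for its number of vertices.

\begin{proposition}\label{prop:girth}
Given $D$ and $0<h\leq D$, there is $R\in\mathbb N$ with the following property. Let $L\geq3$ and $k\geq(D+1)^{RL}$. Let $F$ be an $(h,k)$-expanding set in $\Gamma$, and let $V\subset F$ satisfy $|V|\leq|F|/200$. Then there is a nonempty connected graph $Y$, with vertices in $F\setminus V$, such that
\begin{enumerate}
\item adjacent vertices of $Y$ are at distance at most $R$ in $\Gamma$;
\item all degrees in $Y$ are at most $100$;
\item $Y$ has no cycle of length at most $L$;
\item $Y$ has at least $24|Y|$ edges.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $R$ with $\rho^R\leq1/100$, and put $P=Q^R$. By Lemma~\ref{lem:cheeger}, $P^j(x,x)\leq100^{-j}$ for $1\leq j\leq L$. Since $P$ is positive semidefinite, all its entries are at most $1/100$. Form a random graph on $F$ by including each pair $\{x,y\}$, $x\neq y$, independently with probability $50P(x,y)$. This graph satisfies (1). Its expected number of edges is
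\[
25\sum_x(1-P(x,x))\geq(25-\tfrac14)|F|.
\]
We make three kinds of deletion.

First, delete one edge from each cycle of length at most $L$. The expected number of cycles of length $j$ is at most $50^j\Tr(P^j)\leq2^{-j}|F|$. Summing over $j\geq3$, the expected loss is at most $|F|/4$.

Second, at each vertex $x$ delete $(d_x-100)_+$ edges, where $d_x$ is its degree in the random graph. The mean and the variance of $d_x$ are at most $50$. Since $(u-50)_+\leq u^2/200$ for all real $u$, we have
\[
\mathbb E(d_x-100)_+\leq\mathbb E(d_x-\mathbb Ed_x-50)_+\leq\tfrac{50}{200}.
\]
The expected loss is again at most $|F|/4$.

Third, delete all edges meeting $V$. The expected loss is at most $50|V|\leq|F|/4$.

For some outcome at least $24|F|$ edges remain. Some connected component of the remaining graph on $F\setminus V$ satisfies (4), and we take it as $Y$.
\end{proof}

A \emph{signing} of $Y$ is a function $\sigma$ from its edges to $\{\pm1\}$. Its \emph{signed adjacency matrix} $A_\sigma$ has entry $\sigma(\{x,y\})$ at adjacent $x,y$, and zero elsewhere. We use the following result without proof.

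\begin{theorem}[Marcus, Spielman and Srivastava {\cite[Section 5]{mss}}]\label{thm:mss}
A finite graph with all degrees at most $d$, where $d\geq2$, has a signing $\sigma$ such that every eigenvalue of $A_\sigma$ is at most $2\sqrt{d-1}$.
\end{theorem}

The bound in \cite{mss} is the spectral radius of the universal cover, which is at most $2\sqrt{d-1}$. For $d=100$ we obtain $A_\sigma\leq20$.

The next lemma expresses that the signs are invisible on small sets. The points of the set need not be close to each other, which will be essential.

\begin{lemma}\label{lem:local}
Let $n\geq2$, and let $Y$ be a signed graph with no cycle of length at most $n^3$. If $d_Y(x,y)\leq n$, let $\kappa(x,y)$ be $2^{-d_Y(x,y)}$ times the product of the signs along the unique geodesic from $x$ to $y$. Otherwise let $\kappa(x,y)=0$. If $c:Y\to\C$ is supported on at most $n$ points, then
\[
\sum_{x,y}\kappa(x,y)\overline{c(x)}c(y)\geq-n2^{-n}\norm c_2^2.
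\]
\end{lemma}
\begin{proof}
Let $B$ be the support of $c$. Let $H$ be the subgraph consisting of $B$ and all geodesics of length at most $n$ between points of $B$. It has fewer than $n^3$ edges, so it is a forest. Let $\kappa_H(x,y)$ be $2^{-d_H(x,y)}$ times the product of the signs along the path in $H$ from $x$ to $y$, and zero if there is no such path. The kernel $2^{-d_H}$ on a forest is positive semidefinite, as in \cite{haagerup}. The product of signs has the form $s(x)s(y)$ for a function $s:H\to\{\pm1\}$. So $\kappa_H$ is positive semidefinite.

Let $x,y\in B$. If $d_Y(x,y)\leq n$, then $\kappa(x,y)=\kappa_H(x,y)$. Otherwise $\kappa(x,y)=0$ and $|\kappa_H(x,y)|\leq2^{-n}$. Hence the $B\times B$ matrix $\kappa-\kappa_H$ has norm at most $n2^{-n}$.
\end{proof}

\section{$C^\ast$-algebras}

\subsection{The full and the reduced algebra}

Let $\A$ be the set of controlled continuous kernels. We regard these as matrices of operators on $\ell^2(Z)$, with $Z$ taken as a discrete set. Thus $\A$ is the unital $\ast$-algebra spanned by the operators $u_tf$. Here $f\in C(Z)$ acts by multiplication, $u_t\delta_z=\delta_{tz}$ for $z\in\dom t$, and $u_t\delta_z=0$ otherwise.

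Let $C^\ast_r(Z,T)$ be the norm closure of $\A$, and let $C^\ast(Z,T)$ be its enveloping $C^\ast$-algebra. Since $\A=C_c(\mathcal G_T)$, these are the reduced and full $C^\ast$-algebras of $\mathcal G_T$.

\begin{definition}
$T$ has \emph{weak containment} on $Z$ if the canonical surjection $\Lambda:C^\ast(Z,T)\to C^\ast_r(Z,T)$ is injective.
\end{definition}

\begin{lemma}\label{lem:state}
A linear functional $\varphi$ on $\A$ with $\varphi(1)=1$ and $\varphi(b^\ast b)\geq0$ for all $b\in\A$ extends to a state on $C^\ast(Z,T)$.
\end{lemma}
\begin{proof}
If $b=u_tf$, then $\norm f_\infty^2-b^\ast b$ is the square of a real function in $C(Z)$. So $\varphi(c^\ast b^\ast bc)\leq\norm f_\infty^2\varphi(c^\ast c)$ for all $c\in\A$. Hence the GNS representation of $\varphi$ is by bounded operators.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $Z_0\subset Z$ be nowhere dense, $a\in\A$ and $C\in\mathbb R$. Suppose that $\ip{a\eta,\eta}$ is real and at most $C\norm\eta^2$ for every finitely supported $\eta$ which vanishes on $Z_0$. Then $a$ is self-adjoint and $\Lambda(a)\leq C$.
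\end{lemma}
\begin{proof}
The operator $a$ preserves $\ell^2$ of each orbit. So it is enough to consider vectors $\eta_z=\sum_ic_i\delta_{s_iz}$, where the sum is finite and the points $s_iz$ are distinct. For $z'$ near $z$ the points $s_iz'$ are defined and distinct, and $\ip{a\eta_{z'},\eta_{z'}}$ depends continuously on $z'$. The $z'$ for which some $s_iz'$ lies in $Z_0$ form a nowhere dense set. The assertion for $\eta_z$ follows by continuity.
\end{proof}

\subsection{Weak containment implies property A}

\begin{theorem}\label{thm:gap}
Suppose that $T$ fails property~A. Then there are a self-adjoint $a\in\A$ and a state $\varphi$ on $C^\ast(Z,T)$ such that
\[
\Lambda(a)\leq20,\qquad\varphi(a)\geq24.
\]
In particular $T$ does not have weak containment.
\end{theorem}
\begin{proof}
Fix a controlled graph $\Gamma$ without property~A. Let $h$ be given by Lemma~\ref{lem:expand}, and $R$ by Proposition~\ref{prop:girth}. Choose $t_1,\dots,t_N\in T$ with disjoint graphs whose union $E$ contains all pairs at distance at most $R$ in $\Gamma$.

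\emph{Step 1: disjoint towers.} For $n\geq2$ we construct a finite signed graph $Y_n$ with vertices in $Z$, a clopen set $O_n$ containing these vertices, and a self-adjoint $a_n\in\A$, with the following properties.
\begin{enumerate}
\item $Y_n$ has at least $24|Y_n|$ edges and no cycle of length at most $n^3$.
\item $O_n$ misses $O_i$ for $i<n$. It is a union of $|Y_n|$ sets which are $j_n$-sparse in $\Gamma$, where $j_n=200\cdot2^n|Y_n|$.
\item The kernel $a_n$ takes values in $\{0,\pm1\}$ and is supported in $E\cap(O_n\times O_n)$. Its restriction to $Y_n\times Y_n$ is the signed adjacency matrix $A_n$ of $Y_n$, and $\Lambda(a_n)\leq20$.
\end{enumerate}
Suppose this has been done for the indices below $n$. Choose $k$ at least $(D+1)^{Rn^3}$ and at least $j_i$ for all $i<n$. Let $F$ be $(h,k)$-expanding, and put $V=F\cap\bigcup_{i<n}O_i$. By Lemma~\ref{lem:sparse}(2),
\[
|V|\leq\sum_{i<n}\frac{|Y_i|\,|F|}{j_i}\leq\frac{|F|}{200}.
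\]
Proposition~\ref{prop:girth} gives a connected graph $Y_n$ which satisfies (1) and misses the closed set $\bigcup_{i<n}O_i$. By Theorem~\ref{thm:mss} we can sign it so that $A_n\leq20$.

The vertices of $Y_n$ lie in one orbit. Fix one of them, $z$, and for each vertex $x$ choose $s_x\in T$ with $s_xz=x$. By Lemmas~\ref{lem:frolik} and \ref{lem:sparse}(1), there is a clopen neighbourhood $W\subset\bigcap_x\dom s_x$ of $z$ such that
\begin{itemize}
\item the sets $s_xW$ are pairwise disjoint, are $j_n$-sparse, and miss $\bigcup_{i<n}O_i$;
\item whenever $x,y$ are adjacent in $Y_n$ and $y=t_lx$, we have $s_y=t_ls_x$ on $W$.
\end{itemize}
Put
\[
O_n=\bigcup_xs_xW,\qquad a_n=\sum_{x,y}A_n(x,y)\,u_{s_x}1_Wu_{s_y}^\ast.
\]
The second condition on $W$ shows that $a_n$ is supported in $E$. On $\ell^2(O_n)\cong\ell^2(Y_n)\otimes\ell^2(W)$ it acts as $A_n\otimes1$. So (2) and (3) hold.

\emph{Step 2: the element $a$.} Write $a_n=\sum_lu_{t_l}f_{l,n}$, where $f_{l,n}\in C(Z)$ is bounded by $1$ and vanishes off $O_n\cap\dom t_l$. Let $O=\bigcup_nO_n$. Since $Z$ is Stonean, there is $f_l\in C(Z)$ which equals $f_{l,n}$ on each $O_n$ and vanishes off the clopen set $\overline O$. Put
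\[
a=\sum_{l=1}^Nu_{t_l}f_l\in\A.
\]
Then $a\delta_z=a_n\delta_z$ for $z\in O_n$, and $a\delta_z=0$ for $z\notin\overline O$. So $a$ agrees with $\bigoplus_na_n$ on finitely supported vectors which vanish on the nowhere dense set $\overline O\setminus O$. By Lemma~\ref{lem:dense}, $a$ is self-adjoint and $\Lambda(a)\leq20$.

\emph{Step 3: the state.} Let $\kappa_n$ be the kernel on $Y_n$ from Lemma~\ref{lem:local}. For $b\in\A$ define
\[
\varphi_n(b)=\frac1{|Y_n|}\sum_{x,y\in Y_n}\kappa_n(x,y)\,b(x,y).
\]
Given $b$, there is $q$ such that every row and every column of $b$ has at most $q$ nonzero entries. Hence $|\varphi_n(b)|\leq q\norm{\Lambda(b)}$. So we may define $\varphi=\lim_n\varphi_n$ along a fixed free ultrafilter, and $\varphi(1)=1$. If $n\geq q$, Lemma~\ref{lem:local} applies to the restriction of each row of $b$ to $Y_n$, and gives
\begin{align*}
\varphi_n(b^\ast b)&=\frac1{|Y_n|}\sum_{w\in Z}\ \sum_{x,y\in Y_n}\kappa_n(x,y)\,\overline{b(w,x)}\,b(w,y)\\
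&\geq-\frac{n2^{-n}}{|Y_n|}\sum_{x\in Y_n}\norm{b\delta_x}^2\ \geq\ -n2^{-n}\norm{\Lambda(b)}^2.
\end{align*}
Thus $\varphi(b^\ast b)\geq0$. By Lemma~\ref{lem:state}, $\varphi$ extends to a state on $C^\ast(Z,T)$.

Finally, $a$ restricts to $A_n$ on $Y_n\times Y_n$, and $\kappa_n(x,y)A_n(x,y)=1/2$ for adjacent $x,y$. So $\varphi_n(a)$ is the number of edges of $Y_n$ divided by $|Y_n|$. Hence $\varphi(a)\geq24$.
\end{proof}

\subsection{Amenability and weak containment}

The next proposition adapts the argument of Matsumura \cite{matsumura}; compare \cite{bew2,kranz}. We give a proof, which requires no separability.

\begin{proposition}\label{prop:matsumura}
If $T$ has property~A and weak containment, then $T$ is amenable.
\end{proposition}
\begin{proof}
Let $M=C(Z)^{\ast\ast}$, and let $\mathcal H$ be its standard Hilbert space. This is the space of half-densities $g\sqrt\mu$, where $\mu$ is a finite positive Radon measure on $Z$ and $g\in L^2(\mu)$. On $\mathcal H$ the algebra $M$ is maximal abelian and is the weak closure of $C(Z)$. For $t\in T$ define a partial isometry by
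\[
v_t(g\sqrt\mu)=(g\circ t^{-1})\sqrt{t_\ast(\mu|_{\dom t})}.
\]
We have $v_sv_t=v_{st}$, $v_t^\ast=v_{t^{-1}}$, and $v_t^\ast fv_t=f\circ t$ for $f\in C(Z)$. Also $v_s1_{[s=t]}=v_t1_{[s=t]}$.

It follows that $\pi(u_tf)=v_tf$ defines a $\ast$-representation of $\A$. To see that it is well defined, consider a finite sum of terms $u_tf$ which is zero. Partition $Z$ into clopen sets on which each $t$ occurring is defined everywhere or nowhere, and any two agree everywhere or nowhere. On each part, the coefficients of each class of agreeing maps sum to zero. So the corresponding sum of terms $v_tf$ is zero.

By weak containment $\pi$ extends to $C^\ast_r(Z,T)$. By Arveson's theorem it extends further to a unital completely positive map $\Phi:B(\ell^2(Z))\to B(\mathcal H)$, and $\A$ lies in the multiplicative domain of $\Phi$. Hence $\Phi(\ell^\infty(Z))$ commutes with $C(Z)$, so it lies in $M$. Moreover $\Phi$ is $C(Z)$-linear, and
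\[
\Phi(f\circ t)=v_t^\ast\Phi(f)v_t\qquad(f\in\ell^\infty(Z)).
\]
For $f\in M$ we write $f\circ t=v_t^\ast fv_t$. The maps $L_{t,l}$ in \eqref{eq:coord} are then defined on $M^N$. They are weak$^\ast$ continuous and are intertwined by $\Phi$.

Fix a finite set $T_1\subset T$ and $\epsilon>0$. Let $m_f$ be a kernel given by property~A for $\bigcup_{t\in T_1}\gr(t)$ and $\epsilon$, supported on the disjoint graphs of $t_1,\dots,t_N$. For $B$ equal to $C(Z)$, $\ell^\infty(Z)$ or $M$, let
\[
\mathcal P(B)=\Bigl\{g\in B^N:\ 0\leq g_j\leq1_{\dom t_j},\ \sum_jg_j=1\Bigr\}.
\]
Let $(K_\alpha)_{\alpha\in J}$ be the finite family of maps $\sum_l\pm L_{t,l}$, for $t\in T_1$ and all choices of signs. By \eqref{eq:coord}, $f\in\mathcal P(\ell^\infty(Z))$ satisfies $K_\alpha f\leq\epsilon$ for all $\alpha$. Therefore $\tilde f=(\Phi(f_j))_j$ lies in $\mathcal P(M)$ and satisfies $K_\alpha\tilde f\leq\epsilon$ for all $\alpha$.

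The set $\mathcal P(C(Z))$ is weak$^\ast$ dense in $\mathcal P(M)$. Indeed, finitely many normal functionals on $M$ are absolutely continuous with respect to a single Radon measure $\mu$. Partition $Z$ into clopen sets on which $\{j:z\in\dom t_j\}$ is constant. On each part, an element of $\mathcal P(M)$ is represented modulo $\mu$ by a Borel map into a simplex. Such a map is an $L^1(\mu)$-limit of locally constant maps into the same simplex.

Suppose that no $g\in\mathcal P(C(Z))$ satisfies $K_\alpha g<2\epsilon$ everywhere for all $\alpha$. Regard $Kg=(K_\alpha g)_\alpha$ as a real continuous function on $Z\times J$. The Hahn--Banach theorem gives a probability measure $\nu$ on $Z\times J$ with $\nu(Kg)\geq2\epsilon$ for all $g\in\mathcal P(C(Z))$. By density $\nu(K\tilde f)\geq2\epsilon$, which is impossible. So such a $g$ exists. By \eqref{eq:coord}, the continuous kernel $m_g$ satisfies Definition~\ref{def:A} for $\bigcup_{t\in T_1}\gr(t)$ and $2\epsilon$.
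\end{proof}

\begin{theorem}\label{thm:main}
Let $T$ be an inverse semigroup of homeomorphisms between clopen subsets of a Stonean space $Z$, containing the identity. The following conditions are equivalent.
\begin{enumerate}
\item $\Lambda:C^\ast(Z,T)\to C^\ast_r(Z,T)$ is an isomorphism.
\item $T$ is amenable.
\item $C^\ast_r(Z,T)$ is nuclear.
\end{enumerate}
\end{theorem}
\begin{proof}
A locally compact Hausdorff \'etale groupoid is amenable if and only if its reduced $C^\ast$-algebra is nuclear, and in that case its full and reduced $C^\ast$-algebras agree \cite[Corollary 5.6.17 and Theorem 5.6.18]{bo}. This gives (2)$\Leftrightarrow$(3) and (2)$\Rightarrow$(1). If (1) holds, then $T$ has property~A by Theorem~\ref{thm:gap}, so it is amenable by Proposition~\ref{prop:matsumura}.
\end{proof}

\begin{remark}
The example in \cite{afs} shows that the theorem fails for principal groupoids with a general totally disconnected unit space. It also fails for groupoids with Stonean unit space if isotropy is allowed. Willett's example \cite{willett} is a bundle over $\mathbb N\cup\{\infty\}$ of finite quotients of the free group $\mathbb F_2$, with $\mathbb F_2$ over $\infty$. The norm of $C^\ast(\mathbb F_2)$ is the limit of the norms from these quotients. Pull this bundle back to $\beta\mathbb N$. The full norm of a compactly supported function is the supremum of its full norms in the fibres. At a free ultrafilter, the norm in the fibre is the limit of the norms in the finite fibres. So the pullback has weak containment, although it contains $\mathbb F_2$ as an isotropy group.
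\end{remark}

\subsection{Metric spaces and groups}

Let $X$ be a metric space of bounded geometry: for each $r$ there is a finite bound on the cardinality of the balls of radius $r$. Let $\C_u[X]$ be the $\ast$-algebra of bounded operators of finite propagation on $\ell^2(X)$. Its closure is the uniform Roe algebra $C^\ast_u(X)$, and its enveloping $C^\ast$-algebra is $C^\ast_{u,\max}(X)$. The Roe algebra $C^\ast(X)$ and its maximal version $C^\ast_{\max}(X)$ \cite{gwy} are defined in the same way from the finite propagation operators on $\ell^2(X)\otimes\ell^2(\mathbb N)$ with compact matrix entries.

\begin{corollary}\label{cor:roe}
For a metric space $X$ of bounded geometry the following conditions are equivalent.
\begin{enumerate}
\item $X$ has property~A.
\item $C^\ast_{u,\max}(X)\to C^\ast_u(X)$ is an isomorphism.
\item $C^\ast_{\max}(X)\to C^\ast(X)$ is an isomorphism.
\end{enumerate}
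\end{corollary}
\begin{proof}
Let $T_0$ consist of the partial bijections of $X$ of bounded displacement, and extend it to $T$ on $Z=\beta X$. By bounded geometry, the controlled subsets of $X\times X$ are those on which the metric is bounded. So property~A for $T_0$ is property~A for $X$, in the form given in \cite{hr}. Restriction to $X\times X$ is an isomorphism $\A\to\C_u[X]$. It preserves the operator norm, by Lemma~\ref{lem:dense} applied to $b^\ast b$ and $Z_0=\beta X\setminus X$. Thus (1)$\Leftrightarrow$(2) follows from Lemma~\ref{lem:beta} and Theorem~\ref{thm:main}. The implication (1)$\Rightarrow$(3) is in \cite{sw}.

Suppose that (2) fails. Then there are a self-adjoint $c\in\C_u[X]$, positive in $C^\ast_u(X)$, and a state $\varphi$ on $C^\ast_{u,\max}(X)$ with $\varphi(c)<0$. Fix a unit vector $e\in\ell^2(\mathbb N)$, with rank one projection $p$. For any bounded finite propagation operator $b$ on $\ell^2(X)\otimes\ell^2(\mathbb N)$, let $b_e\in\C_u[X]$ be its compression to $\ell^2(X)\otimes e$. Put $\psi(b)=\varphi(b_e)$.

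If $b$ has propagation at most $r$, then $(b^\ast b)_e=\sum_wG_w$, where
\[
G_w(x,y)=\ip{b(w,y)e,b(w,x)e}.
\]
The matrices $G_w$ are positive and uniformly bounded, and $G_w$ is supported on the $r$-ball about $w$. Split $X$ into finitely many sets $X_i$ whose points have disjoint $r$-balls. Then $(b^\ast b)_e$ is the sum of the squares of the operators $\sum_{w\in X_i}G_w^{1/2}\in\C_u[X]$. So $\psi$ is positive. Its GNS representation is bounded by the proof of Lemma~\ref{lem:state}, with $\ell^\infty(X,B(\ell^2(\mathbb N)))$ in place of $C(Z)$. The element $c\otimes p$ is positive in $C^\ast(X)$ but not in this representation. So (3) fails.
\end{proof}

If a discrete group $G$ acts freely on $Z$ and $T$ consists of the restrictions of its elements, then $\A$ is the algebraic crossed product. So Theorem~\ref{thm:main} gives:

\begin{corollary}\label{cor:free}
A free action of a discrete group $G$ on a Stonean space $Z$ is amenable if and only if $C(Z)\rtimes_{\max}G=C(Z)\rtimes_rG$.
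\end{corollary}

Let $M(G)$ be the universal minimal flow of $G$, and let $\partial_FG$ be its Furstenberg boundary. Let $\rtimes_{\mathrm{inj}}$ be the largest crossed product functor which preserves injectivity of morphisms \cite{bew1}.

\begin{corollary}\label{cor:groups}
For a discrete group $G$ the following conditions are equivalent.
\begin{enumerate}
\item $G$ is exact.
\item $\ell^\infty(G)\rtimes_{\max}G=\ell^\infty(G)\rtimes_rG$.
\item $C(M(G))\rtimes_{\max}G=C(M(G))\rtimes_rG$.
\item $B\rtimes_{\mathrm{inj}}G=B\rtimes_rG$ for every $G$-$C^\ast$-algebra $B$.
\end{enumerate}
If $C^\ast_r(G)$ is simple, they are also equivalent to
\begin{enumerate}
\item[(5)] $C(\partial_FG)\rtimes_{\max}G=C(\partial_FG)\rtimes_rG$.
\end{enumerate}
\end{corollary}
\begin{proof}
The group $G$ is exact if and only if it acts amenably on some compact space, if and only if it acts amenably on $\beta G$ \cite[Section 5.1]{bo}. The action on $\beta G$ is free, because by Lemma~\ref{lem:frolik} the fixed point set of $g\neq1$ is open, and it misses $G$. The flow $M(G)$ is a closed invariant subset of $\beta G$ and a retract of it \cite{ellis}. So it is Stonean and free, and it is amenable when $G$ is exact. Corollary~\ref{cor:free} now gives the equivalence of (1), (2) and (3).

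By \cite{bew1}, (1) implies (4), and $\ell^\infty(G)\rtimes_{\mathrm{inj}}G=\ell^\infty(G)\rtimes_{\max}G$ for every $G$. So (4) implies (2).

The space $\partial_FG$ is Stonean, and the action on it is amenable if and only if $G$ is exact \cite{kk}. The action is free when $C^\ast_r(G)$ is simple \cite{kk,bkko}. So Corollary~\ref{cor:free} applies once more.
\end{proof}

\subsection{Left cancellative semigroups}

Let $S$ be a left cancellative semigroup with identity. As in \cite{norling}, $I_l(S)$ is the inverse semigroup generated by the partial bijections $\lambda_s:x\mapsto sx$ of $S$. The corresponding isometries $V_s$ on $\ell^2(S)$ generate $C^\ast_r(S)$.

Let $\C_u[S]$ be the $\ast$-algebra generated by the $V_s$ and $\ell^\infty(S)$. Write $C^\ast_u(S)$ for its closure and $C^\ast_{u,\max}(S)$ for its enveloping $C^\ast$-algebra. As in the proof of Corollary~\ref{cor:roe}, these are the reduced and full algebras of $I_l(S)$ acting on $\beta S$. There is a commutative diagram
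\[
\begin{array}{ccccc}
C^\ast_0(I_l(S))&\xrightarrow{\ \Lambda_0\ }&C^\ast_{r,0}(I_l(S))&\longrightarrow&C^\ast_r(S)\\
\downarrow&&&&\downarrow\\
C^\ast_{u,\max}(S)&&\xrightarrow{\qquad\ \Lambda\ \qquad}&&C^\ast_u(S)
\end{array}
\]
whose top row is taken from \cite{norling}. The last part of the next proof uses Ozawa's kernels from \cite{ozawa}.

\begin{theorem}\label{thm:semigroup}
For a left cancellative semigroup $S$ the following conditions are equivalent.
\begin{enumerate}
\item $\Lambda:C^\ast_{u,\max}(S)\to C^\ast_u(S)$ is an isomorphism.
\item $C^\ast_u(S)$ is nuclear.
\item $I_l(S)$ has property~A on $S$.
\end{enumerate}
They imply that $C^\ast_r(S)$ is exact. If $S$ embeds into a group, they are equivalent to exactness of $C^\ast_r(S)$.
\end{theorem}
\begin{proof}
The three conditions are equivalent by Lemma~\ref{lem:beta} and Theorem~\ref{thm:main}. A subalgebra of a nuclear $C^\ast$-algebra is exact.

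Suppose that $S\subset G$, that $C^\ast_r(S)$ is exact, and that (3) fails. Every element of $I_l(S)$ is a product of maps $\lambda_s^{\pm1}$. So there is a finite set $\Sigma\subset S$ such that the graph $\Gamma$ on $S$ with edges $\{x,sx\}$, for $s\in\Sigma\setminus\{1\}$, fails property~A. Its degrees are at most $D=2|\Sigma|$. Let $h$ be given by Lemma~\ref{lem:expand}, and choose $\epsilon>0$ with
\begin{equation}\label{eq:eps}
\frac{h^2}{2D}(1-\epsilon)>2D\epsilon.
\end{equation}

By exactness and Arveson's theorem, there are unital completely positive maps $\theta:B(\ell^2(S))\to M_n(\C)$ and $\psi:M_n(\C)\to B(\ell^2(S))$ with $\norm{\psi\theta(V_s)-V_s}<\epsilon$ for $s\in\Sigma$. Normal maps are point-norm dense among the possible $\theta$. After a further approximation we may therefore assume that $\theta$ factors through the compression to $\ell^2(S_0)$, for a finite set $S_0\subset S$.

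Let $w_g$ be the compression to $\ell^2(S)$ of left translation by $g$ on $\ell^2(G)$. Then $w_s=V_s$ for $s\in S$. Define
\[
\kappa(x,y)=\ip{\psi\theta(w_{xy^{-1}})\delta_y,\delta_x}\qquad(x,y\in S).
\]
The operator matrix $(w_{xy^{-1}})_{x,y}$ is positive, so $\kappa$ is positive semidefinite. It equals $1$ on the diagonal and is within $\epsilon$ of $1$ on the edges of $\Gamma$. It vanishes unless $xy^{-1}\in S_0S_0^{-1}$. Thus $\kappa$ is a bounded positive operator with a bounded number of nonzero entries in each row.

Choose a real polynomial $b$ in $\kappa$ with $\norm{b^2-\kappa}\leq\epsilon$. For some $k$, every row of $b$ has at most $k$ nonzero entries. Also $\norm{b\delta_x}^2\geq1-\epsilon$ for all $x$, and $\norm{b\delta_x-b\delta_y}^2\leq4\epsilon$ for adjacent $x,y$. Let $F$ be $(h,k)$-expanding. Apply Lemma~\ref{lem:cheeger}(1) to the restriction of each row of $b$ to $F$, and sum over the rows. This gives
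\[
\frac{h^2}{2D}(1-\epsilon)|F|\leq\sum_{\text{edges }\{x,y\}\text{ in }F}\norm{b\delta_x-b\delta_y}^2\leq2D\epsilon|F|,
\]
which contradicts \eqref{eq:eps}.
\end{proof}

\begin{remark}
Theorem~\ref{thm:semigroup} concerns the bottom row of the diagram. It does not decide when $\Lambda_0$ is injective, since the spectrum of the idempotents of $I_l(S)$ is rarely Stonean. We also do not know whether simplicity of $C^\ast_r(G)$ can be omitted in Corollary~\ref{cor:groups}(5).
\end{remark}

\end{document}
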